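\documentclass{scrartcl}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\bt}{\mathbf t}
\newcommand{\ff}{\mathbf f}
\newcommand{\cc}{\mathbf c}
\newcommand{\Ar}{\mathcal A}
\newcommand{\eps}{\varepsilon}

\title{Local limits of hypermaps and constellations in high genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A hypermap is a map whose faces are properly colored in black and white. We prescribe the degrees of the faces of both colors, as well as the genus, which may grow linearly with the size. We prove that a uniform hypermap then converges locally to an infinite hypermap of the plane. The same holds for constellations, and no moment assumption is made on the degrees. This extends the theorems of Budzinski and Louf from one degree sequence to two, and settles the heavy-tailed case that they left open. We also count these objects up to a subexponential factor: for bounded degrees, the answer is governed by the area of a loop of the spectral curve.

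The main step is to show that given face weights admit at most one infinite Boltzmann hypermap. We obtain it from the accessibility method of \cite{BEL26,Lej26}, by sending the marked vertex to infinity.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{General motivations}

Benjamini and Curien conjectured that a uniform triangulation whose genus is proportional to its size looks locally like a random hyperbolic triangulation of the plane \cite{Cur16}. Budzinski and Louf proved this \cite{BL21}, then extended it to bipartite maps with prescribed face degrees \cite{BL22}. In the language of ramified coverings of the sphere, these theorems control one arbitrary ramification profile. The next case is that of two profiles, which is the setting of double Hurwitz problems and of the two-matrix model. Its objects are hypermaps and constellations. They include Eulerian triangulations and, by duality, bipartite maps with prescribed vertex degrees.

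The second profile brings a new difficulty. When an ordinary map is explored, the unexplored region is described by one integer, its perimeter. For a hypermap it is described by an arbitrary word in two colors, and the possible limits are the positive solutions of a linear system indexed by all words. Such mixed boundaries are precisely what the accessibility method was designed for, in the finite planar case. We shall see that it also solves this system.

\subsection{Lexicon and definitions}

A \emph{hypermap} is a connected oriented gluing of white and black polygons, its \emph{faces}, in which every white side is glued to a black side. Degrees $1$ and $2$ are allowed, and hypermaps are rooted at an edge. The dual map is called the \emph{face graph}, and local convergence refers to its balls around the root. We orient each edge with its white side on the right. A hypermap is an \emph{$m$-constellation} if its vertices can be labeled by $\Z/m\Z$ so that the label increases by $1$ along each edge. This is no condition for $m=1$. It is automatic for a planar hypermap whose degrees are multiples of $m$. If all black faces have degree $2$, we recover ordinary maps for $m=1$ and bipartite maps for $m=2$.

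The \emph{type} $\sigma$ of a face consists of its color and its degree $|\sigma|$. A vector $\ff=(f_\sigma)$ is \emph{balanced} if $\sum|\sigma|f_\sigma$ has the same value $n(\ff)$ over white types and over black types. We write $F(\ff)=\sum f_\sigma$. The \emph{profile} of a hypermap is the balanced vector counting its faces by type. A hypermap of genus $g$ then has $n$ edges and $n-F+2-2g$ vertices. We fix $m$ and let $Z(\ff,g)$ be the number of $m$-constellations with profile $\ff$ and genus $g$.

Let $w$ be a non-empty word in the letters $X$ (a white side) and $Y$ (a black side). Its \emph{charge} is the number of $X$'s minus the number of $Y$'s. A \emph{filling} of $w$ is a connected gluing of faces and of one extra rooted polygon, the \emph{boundary}, whose sides are colored according to $w$. Opening the root edge turns a hypermap into a filling of $XY$. A \emph{patch} is a finite connected partial gluing. Its free sides form \emph{holes}, each carrying a cyclic word. If a patch $e$ contains the boundary, $e\subset M$ means that the filling $M$ is obtained by gluing further. To \emph{peel} a free side is to reveal what it is glued to, as in \cite{Bud16}. An infinite filling is \emph{planar and one-ended} if each of its patches is planar and has all its holes but one filled by finitely many faces.

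\subsection{Weights and generating series}

We give a weight $t$ to each vertex, and weights $\bt=(t_\sigma)=(t_p^\circ,t_q^\bullet)$ to the faces. The product of the face weights of a patch $e$ is written $\bt^e$. Let $\tau(w)$ be the total weight of the finite planar fillings of $w$, with $\tau(\emptyset)=t$, and set
\[
H(\xi,\eta)=1+\sum_{i,j\ge0}\tau(X^iY^j)\,\xi^{-i-1}\eta^{-j-1}.
\]
The Laurent series $x(z)=\sum_{i\ge-1}a_iz^{-i}$ and $y(z)=z^{-1}+\sum_{i\ge0}b_iz^i$ are defined by
\begin{equation}\label{eq:xy}
a_i=t\,\delta_{i,-1}+\sum_q t_q^\bullet\,[z^{-i}]y^{q-1},\qquad b_i=\sum_p t_p^\circ\,[z^i]x^{p-1}.
\end{equation}
Their coefficients are power series in the weights, with nonnegative coefficients.

Numerical weights are nonnegative, and $t=1$ unless stated otherwise. We always assume that their support is \emph{nondegenerate}: it contains a white degree $p$ and a black degree $q$ with $(p-1)(q-1)\ge2$. The letter $d$ denotes the gcd of the degrees in the support. The weights are \emph{admissible} if all the $\tau(w)$ are finite. Finitely supported weights are \emph{subcritical} if all nearby weights with the same support are admissible.

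\begin{Def}\label{def:boltzmann}
An \emph{infinite Boltzmann hypermap} with weights $\bt$ is a random infinite, planar and one-ended hypermap $M$ for which there is a function $h$ on cyclic words such that $\PP(e\subset M)=\bt^e\,h(w)$ for every planar patch $e$ with a single hole $w$.
\end{Def}

\subsection{What was known before}

\subsubsection{On local limits}

The theorem of \cite{BL22} assumes that the limiting root face has finite mean degree. Without this assumption, the subsequential limits are shown there to be mixtures of Boltzmann maps, and convergence is left open. The proofs of \cite{BL21,BL22} rely on recurrences coming from integrable hierarchies. For triangulations, Lions \cite{Lio26} replaced these by coarse estimates, an idea that we also follow. For two degree sequences, Tokka \cite{Tok26} treated regular bipartite planar maps, and expects an extension to other bounded degree distributions. We know of no earlier local limit in high genus in which both colors have faces of degree larger than $2$.

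We shall use the following result \cite[Theorem 3]{BL21}. For $\gamma\in(0,\frac14)$, put
\begin{equation}\label{eq:BLd}
\lambda=\frac{\gamma}{(1+8\gamma)^{3/2}},\qquad
D(\lambda)=\frac{\gamma}{(1+8\gamma)\sqrt{1-4\gamma}}\log\frac{1+\sqrt{1-4\gamma}}{1-\sqrt{1-4\gamma}}.
\end{equation}
The function $D$ increases from $0$ to $\frac16$. Define $\lambda_u$, for $u>2$, by $6D(\lambda_u)=1-2/u$. When $N/g$ has a limit in $(2,\infty)$, the number of rooted triangulations with $2N$ faces and genus $g$ is
\begin{equation}\label{eq:BL}
(12g/\mathrm e)^{2g}\exp\Big(-g\int_2^{N/g}\log\lambda_u\,du+o(N)\Big).
\end{equation}

\subsubsection{On accessibility}

The method of Bouttier, Eynard and Lejeune \cite{BEL26}, which Lejeune \cite{Lej26} extended to every boundary word, marks a vertex and isolates the vertices that can reach it. The rest of the hypermap consists of satellites attached by bridges. The accessible part is counted by slices \cite{AB25}, and its weight does not depend on the order of its boundary letters. For the words $X^iY^j$ this gives the identity of formal series
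\begin{equation}\label{eq:access}
\partial_tH(\xi,\eta)=H(\xi,\eta)\,[z^0]\frac1{(\xi-x(z))(\eta-y(z))}.
\end{equation}
The feature that matters to us is that a problem about words becomes a problem about a \emph{commutative} ring, in which one can multiply.

\subsection{Goals and outline of the article}

We write $[k]_\omega=\sinh(k\omega)/\sinh\omega$, with $[k]_0=k$.

\begin{thm}\label{th:class}
There is at most one law of infinite Boltzmann hypermap with weights $\bt$, which we denote by $\HH_\bt$. It exists if and only if $\bt$ is admissible and the system
\begin{equation}\label{eq:node}
a_{-1}=\sum_{i\ge1}a_i\,r^{-i-1}[i]_\omega,\qquad 1=\sum_{i\ge1}b_i\,r^{i+1}[i]_\omega
\end{equation}
has a solution $r>0$, $\omega\ge0$. This solution is then unique, and the vertices of $\HH_\bt$ have finite degrees. For $i\equiv j\pmod d$, the numbers $h(X^iY^j)$ are proportional to the coefficients of
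\[
H(\xi,\eta)\sum_{k\ge1}r^k[k]_\omega\,[z^k]\frac1{(\xi-x(z))(\eta-y(z))}.
\]
\end{thm}

We say that a sequence $(\ff,g)$ \emph{converges to} $(\alpha,\theta)$ if $n=n(\ff)\to\infty$, $g/n\to\theta$ and $f_\sigma/n\to\alpha_\sigma$ for all $\sigma$, where $\alpha$ is balanced and $n(\alpha)=1$. The number of vertices per edge then tends to $1-F(\alpha)-2\theta$. Here is our main result.

\begin{thm}\label{th:main}
Let $(\ff,g)$ converge to $(\alpha,\theta)$, with $0\le2\theta<1-F(\alpha)$. Let $d$ be the gcd of the degrees in the support of $\alpha$. Assume that $m$ divides $d$, and that $d$ divides all the degrees occurring in $\ff$. Then a uniform $m$-constellation with profile $\ff$ and genus $g$ converges locally to $\HH_\bt$, for weights $\bt$ that depend only on $(\alpha,\theta)$. Moreover,
\[
\boxed{Z(\ff,g)=(2g)!\;m^{-2g}\exp\big(n\,s(\alpha,\theta)+o(n)\big),}
\]
where $s(\alpha,\theta)$ is finite and does not depend on $m$.
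\end{thm}

The divisibility assumption is automatic for bipartite maps, so this removes the moment condition of \cite{BL22}. The planar case $g=0$ is included.

When $\omega>0$, System \eqref{eq:node} says that the curve $(x(z),y(z))$ visits the same point at $z_\pm=r\mathrm e^{\pm\omega}$. Let
\[
\Ar(\bt)=\int_{z_-}^{z_+}x(z)\,y'(z)\,dz
\]
be the area of the resulting loop.

\begin{thm}\label{th:entropy}
If $\alpha$ has finite support $S$, then
\begin{equation}\label{eq:s}
s(\alpha,\theta)=\inf_{\bt}\big(-\langle\alpha,\log\bt\rangle-2\theta\log\Ar(\bt)\big),
\end{equation}
where $\bt$ runs over the subcritical weights with support $S$. For $\theta>0$, the infimum is attained at the weights of Theorem \ref{th:main}.
\end{thm}

That such an integral should govern the growth in the genus is a familiar prediction in physics, where it is called an instanton action; see \cite{KK04} for the two-matrix model.

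Theorem \ref{th:class} is proved in Section \ref{sec:class}. Section \ref{sec:local} shows that an estimate of $Z$ at the exponential scale is enough to obtain a local limit. Section \ref{sec:entropy} establishes this estimate and concludes.

\section{A classification of infinite hypermaps}\label{sec:class}

\subsection{A few reminders on peeling}

Peeling a black side gives Tutte's equation
\begin{equation}\label{eq:tutte}
\tau(Yw)=\sum_pt_p^\circ\,\tau(X^{p-1}w)+\sum_{w=uXv}\tau(u)\tau(v).
\end{equation}
We call its linearization
\begin{equation}\label{eq:white}
h(Yw)=\sum_pt_p^\circ\,h(X^{p-1}w)+\sum_{w=uXv}\big(h(u)\tau(v)+\tau(u)h(v)\big)
\end{equation}
the \emph{white equation}. Exchanging the colors gives the \emph{black equation}. For admissible weights, a real function on cyclic words is \emph{harmonic} if it satisfies both equations, with absolutely convergent sums, and vanishes on $\emptyset$ and on the words whose charge is not in $d\Z$. By induction on the number of $Y$'s, \eqref{eq:white} expresses each $h(w)$ as a fixed nonnegative combination of the $h(X^i)$.

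A \emph{move} is a substitution $Y\to X^{p-1}$ with $t_p^\circ>0$, a substitution $X\to Y^{q-1}$ with $t_q^\bullet>0$, or the deletion of a factor $XY$ or $YX$. Each move is a peeling step that keeps a patch planar and creates no new hole.

\begin{lem}\label{lem:moves}
A non-empty word $u$ can be turned by moves into any word $u'$ with the same charge modulo $d$.
\end{lem}

\begin{proof}
Take $p,q$ as in the nondegeneracy assumption. The moves $X\to Y^{q-1}\to X^{(p-1)(q-1)}$ produce arbitrarily long powers of $X$. The integers $c$ such that $X^N$ can be turned into $X^{N+c}$ for all large $N$ form a semigroup. It contains a positive integer, the integer $-q'$ for each black degree $q'$, and $p'-q$ for each white degree $p'$. It is therefore $d\Z$. Since $X^q$ can be erased, the lemma holds for powers of $X$, and likewise for powers of $Y$. Finally, $Y$ can be turned into $X^{p-1}$, and $X^j$ into $Y^{j(q-1)}$ and then into $Y$ when $j\ge1$ and $j\equiv-1\pmod d$.
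\end{proof}

As a consequence, if $G$ is $\tau$ or a nonnegative harmonic function, then
\begin{equation}\label{eq:energy}
G(u'w)\le C_{u,u'}\,G(uw)\qquad\text{for all }w.
\end{equation}
Only the inequalities $\ge$ in the equations are used here.

\begin{lem}\label{lem:measure}
Let $h\ge0$ be harmonic. For each $w$ there is a measure $\mu_w$ on infinite, planar and one-ended fillings of $w$, with finite vertex degrees, such that for every planar patch $e$ with holes $w_1,\dots,w_k$,
\begin{equation}\label{eq:Pi}
\mu_w(e\subset M)=\Pi(e):=\bt^e\sum_ih(w_i)\prod_{j\ne i}\tau(w_j).
\end{equation}
Conversely, an infinite Boltzmann hypermap has admissible weights, its function $h$ is harmonic, and its law is $\mu_{XY}$.
\end{lem}

\begin{proof}
Set $\Pi=0$ on non-planar patches. By \eqref{eq:tutte}, \eqref{eq:white} and their black versions, $\Pi(e)$ is the sum of $\Pi$ over the outcomes of peeling any given free side. Peeling in breadth-first order thus defines a measure. Peeling from $e$ until a large ball is complete gives \eqref{eq:Pi}. Patches without holes have mass zero, so $M$ is infinite. The $i$-th term of \eqref{eq:Pi} is the mass of the event that all the other holes have finite fillings, so $M$ is one-ended.

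A corner of a hole can be closed by a bounded number of moves that leave the hole non-empty: lengthen the hole, make the two letters at the corner different, and delete them. By \eqref{eq:energy}, these moves have conditional probability bounded below, uniformly in the patch. By L\'evy's zero-one law, every vertex is eventually closed.

For the converse, Lemma \ref{lem:moves} realizes any non-empty word with charge in $d\Z$ as the only hole of a patch of positive weight. Peel one of its sides. If the hole splits, exactly one part has a finite filling, and we sum over this filling. This gives the finiteness of $\tau$, the two equations, and \eqref{eq:Pi}.
\end{proof}

\subsection{Accessibility for an arbitrary derivation}

Our first task is to replace $\partial_t$ in \eqref{eq:access} by any derivative $\delta$ with respect to the weights. We work with formal series. Every monomial involves finitely many weights, so we may assume that $x$ and $y$ are Laurent polynomials. We write $[\,\cdot\,]_+$ and $[\,\cdot\,]_-$ for the parts of positive and negative degree in $z$. The next formula is standard for the two-matrix model \cite{Eyn16}.

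\begin{lem}\label{lem:variation}
Every solution of the linearization of \eqref{eq:xy} satisfies
\[
\Omega_\delta:=x'\delta y-y'\delta x=\frac{\delta t}z+\frac d{dz}\sum_p\frac{\delta t_p^\circ\,[x^p]_+-\delta t_p^\bullet\,[y^p]_-}p .
\]
\end{lem}

\begin{proof}
At infinity, $y=\sum t_p^\circ x^{p-1}+O(1/z)$, hence $\Omega_\delta=\sum\delta t_p^\circ x^{p-1}x'+O(1/z)$. At zero, $x=\sum t_p^\bullet y^{p-1}+tz+O(z^2)$ and $\delta y=O(1)$, hence $\Omega_\delta=-\sum\delta t_p^\bullet y^{p-1}y'+\delta t/z+O(1)$. These two expansions determine a Laurent polynomial.
\end{proof}

\begin{prop}\label{prop:pi}
For each word $w$ there is a polynomial $\pi_w(x,y)$, whose coefficients are polynomials in the values of $\tau$, such that $\rho_k(w):=[z^k]\pi_w(x(z),y(z))$ is a function of the cyclic word, and satisfies the white equation for $k>0$ and the black equation for $k<0$. We have
\begin{align}
\sum_{i,j}\pi_{X^iY^j}\,\xi^{-i-1}\eta^{-j-1}&=\frac{H(\xi,\eta)}{(\xi-x)(\eta-y)},\label{eq:pi}\\
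q\,\frac{\partial\tau(X^i)}{\partial t_q^\bullet}&=\sum_{k\ge1}k\,[z^k]x^i\,[z^{-k}]y^q.\label{eq:cyl}
\end{align}
\end{prop}

\begin{proof}
Set $L_{ij}=\frac1{j+1}[z^{-1}]x^ix'y^{j+1}$. An integration by parts gives $\delta L_{ij}=[z^{-1}]x^iy^j\Omega_\delta$, and in particular $\partial_tL_{ij}=[z^0]x^iy^j$. At $t=0$, System \eqref{eq:xy} gives $a_{-1}=0$ and $y=z^{-1}+b_0$. Then $x$ is a polynomial in $y$ and $L_{ij}=0$, while $H=1$. We can therefore integrate \eqref{eq:access} into
\[
\log H=\sum_{i,j}L_{ij}\,\xi^{-i-1}\eta^{-j-1}.
\]
Next, apply \eqref{eq:tutte} to $YXw$ and to $YwX$, and subtract:
\[
\tau(YXw)-\tau(XYw)=\sum_{w=uXv}\big(\tau(uX)\tau(v)-\tau(u)\tau(Xv)\big).
\]
By induction on the length, $\tau(w)$ is thus a polynomial with constant coefficients in the $\tau(X^iY^j)$, as found by Eynard and Orantin \cite{EO05}. It is hence a polynomial $P_w$ in the $L_{ij}$. We put $\pi_w=\sum_{i,j}(\partial P_w/\partial L_{ij})\,x^iy^j$, which satisfies \eqref{eq:pi} and $\delta\tau(w)=[z^{-1}]\pi_w\Omega_\delta$. Thus
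\[
q\,\frac{\partial\tau}{\partial t_q^\bullet}=\sum_{k=1}^qk\,[z^{-k}]y^q\,\rho_k,\qquad
p\,\frac{\partial\tau}{\partial t_p^\circ}=\sum_{k=1}^pk\,[z^k]x^p\,\rho_{-k}.
\]
The first relation contains \eqref{eq:cyl}, since $\pi_{X^i}=x^i$. Differentiating \eqref{eq:tutte} shows that $\partial\tau/\partial t_q^\bullet$ satisfies the white equation, and similarly $\partial\tau/\partial t_p^\circ$ satisfies the black one. Both relations are triangular with nonzero diagonal, which concludes.
\end{proof}

\begin{rem}
One should think of a monomial $x^iy^j$ of $\pi_w$ as the boundary of the accessible component in \cite[Theorem 1]{Lej26}, and of its coefficient as the weight of the satellites. Formula \eqref{eq:cyl} is the cylinder formula of \cite{AB25}.
\end{rem}

\begin{lem}\label{lem:finite}
For admissible weights, all the numbers $[z^k]x^iy^j$ are finite. They are locally bounded among admissible weights with a given finite support.
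\end{lem}

\begin{proof}
For $t\in[\frac12,1)$, the series $\partial_t\tau(w)$ converge, and Lemma \ref{lem:moves} gives $\partial_t\tau(w)\le C_w\,\partial_t\tau(XY)$. Put $u=[z^0]xy$. By \eqref{eq:access}, $\partial_t\tau(XY)=u+t$ and $[z^0]x^iy^j\le\partial_t\tau(X^iY^j)$. Hence
\[
u^2\le[z^0]x^2y^2\le C(u+1).
\]
So $u$, and then every $[z^0]x^iy^j$, stays bounded as $t\uparrow1$, with locally uniform constants. The other coefficients are bounded by these, since $[z^{-1}]y=1$ and $[z]x\ge1$ at $t=1$.
\end{proof}

The white and black equations now show that $\rho_k(w)\ge0$ for $k\neq0$, and that $\rho_k(w)=0$ unless $k$ is congruent to the charge of $w$ modulo $d$.

\subsection{Sending the marked vertex to infinity}

Let $\bt$ be admissible. A real sequence $\Psi$ supported on $d\Z$ is an \emph{annihilator} if, for all $i,j\ge0$, the series $\sum_k\Psi(k)[z^k]x^iy^j$ converges absolutely and equals zero. In particular $\Psi(0)=0$. By Proposition \ref{prop:pi},
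\[
h_\Psi:=\sum_{k>0}\Psi(k)\rho_k=-\sum_{k<0}\Psi(k)\rho_k
\]
is then harmonic. By triangularity, its values on the words $X^i$ and $Y^j$ determine $\Psi$.

\begin{prop}\label{prop:psi}
Every harmonic function $h\ge0$ is of the form $h_\Psi$, with $k\Psi(k)\ge0$ for all $k$. Moreover,
\begin{equation}\label{eq:domination}
\sum_k|\Psi(k)|\,[z^k]x^iy^j\le2\,h(X^iY^j).
\end{equation}
\end{prop}

\begin{proof}
We cut along a shortest directed cycle, as in the trumpet decomposition of \cite{AB25}. In a filling of $X^i$, regard the boundary as a white face. Call a finite set $U$ of faces \emph{closed} if it contains the boundary and all the neighbors of its black faces. The number $c(U)$ of edges leaving $U$ is then the total white degree of $U$ minus its total black degree. Closed sets are stable under union and intersection, and
\begin{equation}\label{eq:modular}
c(U\cup U')+c(U\cap U')=c(U)+c(U').
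\end{equation}
There is thus a smallest closed set $U_*$ minimizing $c$. It is connected. Its complement has no finite component, since adding one would decrease $c$. Under $\mu_{X^i}$, it therefore spans a patch with a single hole $X^k$, where $1\le k\le i$.

By \eqref{eq:modular}, a patch $e\subset M$ with a single hole $X^k$ is $U_*$ if and only if two conditions hold. First, the proper closed subsets of $e$ have $c>k$. Second, the filling of the hole is \emph{tight}, meaning that its closed sets have $c\ge k$. Let $R_{ik}$ be the total weight of the planar patches satisfying the first condition, so that $R_{ii}=1$. By \eqref{eq:Pi},
\[
h(X^i)=\sum_{k\le i}R_{ik}\,\mu_{X^k}(\text{tight}).
\]
To identify $R$, apply the same decomposition to finite planar fillings with a marked black face of degree $q$, requiring closed sets to avoid this face. It writes the left-hand side of \eqref{eq:cyl} as $\sum_{k\le\min(i,q)}R_{ik}N_{kq}$. The right-hand side is another lower-upper triangular factorization of the same matrix, with nonzero diagonals. By uniqueness of such factorizations, $R_{ik}=a_{-1}^{-k}[z^k]x^i$.

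We have found numbers $\psi(k)\ge0$, supported on multiples of $d$, such that $h=\sum_{k>0}\psi(k)\rho_k$ on the words $X^i$. The white equation extends this equality to all words. Exchanging the colors gives $h=\sum_{k>0}\tilde\psi(k)\rho_{-k}$ with $\tilde\psi\ge0$. Since $H$ is invertible and has nonnegative coefficients, \eqref{eq:pi} yields
\[
\sum_{k>0}\psi(k)[z^k]x^iy^j=\sum_{k>0}\tilde\psi(k)[z^{-k}]x^iy^j\le h(X^iY^j).
\]
It remains to set $\Psi(k)=\psi(k)$ and $\Psi(-k)=-\tilde\psi(k)$.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{th:class}}

We now multiply the accessible component by $y^d$. This plays the role of the translations in the argument of Choquet and Deny \cite{CD60}. We shall need the one-sided version of their theorem, due to Shanbhag \cite{Sha77}: \emph{if $(v_k)_{k\ge0}$ is nonnegative, not identically zero, and satisfies $v_k=\sum_{i\ge1}c_iv_{k+i}$ for all $k\ge0$, with $c_i\ge0$ and $c_1>0$, then $v_k=v_0\beta^k$ for some $\beta>0$.}

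\paragraph{Reduction to extreme functions.}
Consider the nonnegative functions with $h(XY)=1$ which satisfy the definition of harmonicity with $\ge$ instead of $=$ in the two equations. By \eqref{eq:energy} and Fatou's lemma, they form a compact metrizable convex set. By Choquet's theorem, a harmonic element is an average of extreme points, almost all of which must be harmonic. It is thus enough to identify an extreme harmonic function $h=h_\Psi$.

\paragraph{An eigenvalue equation.}
Put $\Psi'(k)=\sum_j\Psi(k+j)[z^j]y^d$. This is again an annihilator. By \eqref{eq:domination} and \eqref{eq:energy}, for all $i\ge1$,
\[
|h_{\Psi'}(X^i)|\le\sum_k|\Psi(k)|\,[z^k]x^iy^d\le2\,h(X^iY^d)\le C\,h(X^i).
\]
By the white equation, $|h_{\Psi'}|\le Ch$ on all words. Since $h$ is extreme, $h_{\Psi'}=\chi h$ for some real $\chi$, and so $\Psi'=\chi\Psi$. With $\psi_k=\Psi(dk)$ and $q_j=[z^{dj}]y^d$, where $q_{-1}=1$, this reads
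\begin{equation}\label{eq:eigen}
\boxed{\chi\,\psi_k=\sum_{j\ge-1}q_j\,\psi_{k+j}\qquad(k\in\Z).}
\end{equation}

\paragraph{Solving Equation \eqref{eq:eigen}.}
Some $\psi_k$ with $k\ge1$ is positive, so $\chi>0$. Give the weight $q_j/\chi$ to a step $j$, and let $\zeta>0$ be the total weight of the first passage paths from $1$ to $0$. Iterating \eqref{eq:eigen} gives $\psi_{k+1}\ge\zeta\psi_k$ for $k\ge0$, so $\zeta$ is finite. A decomposition at the first step shows that the numbers $p_j=q_j\zeta^j/\chi$ sum to $1$. The differences $v_k=\psi_{k+1}\zeta^{-k-1}-\psi_k\zeta^{-k}$ are nonnegative for $k\ge0$, and \eqref{eq:eigen} becomes
\[
p_{-1}v_k=\sum_{i\ge1}v_{k+i}\sum_{j\ge i}p_j .
\]
The coefficient of $v_{k+1}$ is positive by nondegeneracy. Hence $v_k=v_0\beta^k$ for $k\ge0$, and then for all $k\in\Z$ by downward induction. As $\psi_0=0$, we find that $\Psi(k)$ is proportional to $r^k[k]_\omega$ on $d\Z$, where $\{r\mathrm e^{\pm\omega}\}=\{\zeta^{1/d},(\beta\zeta)^{1/d}\}$. Now $\Psi$ annihilates $x^d$ and $y^d$. So each of $x$ and $y$ takes the same finite value at these two points, or has a vanishing derivative at $r$ if $\omega=0$. This is \eqref{eq:node}.

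\paragraph{End of the proof.}
The quantity $[i]_\omega$ is nondecreasing in $\omega\ge0$, and increasing if $i\ge2$. Suppose that $(r,\omega)$ and $(r',\omega')$ solve \eqref{eq:node} with $\omega'>\omega$. The first equation gives $r'\ge r$ and the second gives $r'\le r$. By nondegeneracy one of them is strict, which is absurd. Thus $\omega$ is unique, and so is $r$. Conversely, if \eqref{eq:node} holds, then $r^k[k]_\omega\mathbf 1_{d\mid k}$ is an annihilator, and its harmonic function is nonnegative and nonzero. Lemma \ref{lem:measure} concludes the proof of Theorem \ref{th:class}.\qed

\section{From an exponential estimate to a local limit}\label{sec:local}

The goal of this section is the following criterion.

\begin{prop}\label{prop:local}
Let $\bt$ be weights with support $S$, with $m\mid d$. Let $(\ff,g)$ converge to $(\alpha,\theta)$, where $\alpha$ vanishes outside $S$, and suppose that $Z(\ff,g)\ge(2g)!\,\mathrm e^{-O(n)}$. Assume that for all balanced integer vectors $\cc,\Delta$ with finite support in $S$, there is $\eps>0$ such that, uniformly in $|j|\le\eps n$,
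\begin{equation}\label{eq:tangent}
Z(\ff+\cc,g)\ge\mathrm e^{-o(n)}Z(\ff,g),\qquad Z(\ff+\cc+j\Delta,g)\le\bt^{-j\Delta}\,\mathrm e^{o(n)}Z(\ff,g).
\end{equation}
Then $\HH_\bt$ exists, and it is the local limit of the uniform $m$-constellation $M$ with profile $\ff$ and genus $g$.
\end{prop}

\subsection{Two elementary tools}

A \emph{gadget} is a planar patch without boundary and with a single hole $XY$. It can be inserted into any edge, which changes neither the genus nor the constellation property.

Every nonzero balanced $\Delta\ge0$ with $F(\Delta)\le n(\Delta)$ is the profile of a gadget. Indeed, assign to each face an integer between $1$ and its degree, with total $F-1$ for each color. There is a bipartite tree with these degrees, and we glue the faces along it. The hole has $n-F+1$ letters of each color, and we delete factors $XY$ or $YX$ until one pair remains. Inserting this gadget at the root gives
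\begin{equation}\label{eq:monotone}
Z(\ff+\Delta,g)\ge Z(\ff,g)
\end{equation}
when the degrees in $\Delta$ are multiples of $m$. Each finite nondegenerate set of types carries a positive balanced integer vector $\Delta_0$ with $F(\Delta_0)<n(\Delta_0)$. In particular, every balanced integer vector on this set is a difference of two gadget profiles.

\begin{lem}\label{lem:coarse}
The number of rooted maps with $n$ edges and genus $g$ that contain $j$ vertex-disjoint cycles whose union does not disconnect the surface is at most $C^nn^{2g-j}$, where $C$ is universal. In particular $Z(\ff,g)\le(\mathrm eC)^n(2g)!$.
\end{lem}

\begin{proof}
Choose a spanning tree containing all edges but one of each cycle. Its union with the cycles does not disconnect the surface, so there is a dual spanning tree avoiding this union. Exactly $2g$ edges are in neither tree, among which the $j$ closing edges. Together with the first tree they form a map with one face, in which the other edges are non-crossing chords.

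There are $C^n$ ways to choose the first tree with its $4g$ dangling half-edges, to mark the edges and half-edges lying on the cycles, and to choose the chords and the root. The marks determine the closing edges. The other half-edges can be matched in at most $(2n)^{2g-j}$ ways.
\end{proof}

\subsection{Convergence of the ratios}

We begin the proof of Proposition \ref{prop:local}. Let $Z(\ff,g;w)$ count the fillings of $w$ with profile $\ff$ and genus $g$ whose vertices can be labeled as in a constellation. Let $w$ be non-empty with charge in $d\Z$. By Lemma \ref{lem:moves}, there are fixed $\cc_1,\cc_2$ such that
\begin{equation}\label{eq:sandwich}
Z(\,\cdot-\cc_1,g)\le Z(\,\cdot\,,g;w)\le Z(\,\cdot+\cc_2,g).
\end{equation}
Fix an integer vector $\cc$ with finite support in $S$, whose white degree minus black degree is the charge of $w$. Fix also a gadget with profile $\Delta$ supported in $S$, and set $Z_j=Z(\ff-\cc+j\Delta,g;w)$. By \eqref{eq:tangent} and \eqref{eq:sandwich}, $Z_j\le\bt^{-j\Delta}\mathrm e^{o(n)}Z_0$.

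Let $N$ be the number of copies of the gadget in a filling. Insertion is a bijection from the fillings counted by $Z_j$ with a marked edge to those counted by $Z_{j+1}$ with a marked copy. It changes $N$ by at most a constant $C$. Let $E_j$ be the number of fillings counted by $Z_j$ with $N\le\kappa n+Cj$. Double counting gives
\[
(n-O(1))\,E_j\le(\kappa n+C(j+1))\,E_{j+1}.
\]
Iterating up to $j=\lfloor\eps n\rfloor$, we get $E_0/Z_0\le\big((\kappa+C\eps)/\bt^\Delta\big)^{j}\mathrm e^{o(n)}$. This tends to zero if $\kappa<\bt^\Delta$ and $\eps$ is small. Removing copies instead of inserting them shows in the same way that $N\ge\kappa n$ is unlikely if $\kappa>\bt^\Delta$. Since $N/n$ is bounded,
\[
\frac{Z_{-1}}{Z_0}=\frac{\E[N]}{n+O(1)}\longrightarrow\bt^\Delta.
\]
Together with \eqref{eq:sandwich}, this shows that along a subsequence the limits
\begin{equation}\label{eq:hlimit}
h(w)=\lim\;\bt^{-\cc}\,\frac{Z(\ff-\cc,g;w)}{Z(\ff,g)}
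\end{equation}
exist in $(0,\infty)$ and do not depend on $\cc$, with $h(XY)=1$. We set $h=0$ on the other words. Fatou's lemma gives $h(YuXv)\ge\tau(u)h(v)$, so $\bt$ is admissible.

\subsection{Short cycles bound small discs}

Fix a finite subset of $S$ and a maximal length. A simple cycle of the face graph is \emph{short} if its types and its length obey these restrictions. It is \emph{$L$-bad} if it is short and bounds no disc with at most $L$ edges.

\begin{lem}\label{lem:bad}
The expected number $B_L$ of $L$-bad cycles of $M$ satisfies $\lim_{L\to\infty}\limsup B_L/n=0$.
\end{lem}

\begin{proof}
A short cycle meets a bounded number of others. If the lemma fails, there is thus $\delta>0$ such that, for every $L$ and along a subsequence, we can select disjoint $L$-bad cycles whose expected number is at least $\delta n$. Cut the surface along them. Let $G$ be the graph whose nodes are the pieces and whose edges are the selected cycles.

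Let $J$ be the largest number of disjoint cycles of the face graph whose union does not disconnect the surface. Lemma \ref{lem:coarse} and the lower bound on $Z(\ff,g)$ give $\E[J]=o(n)$. The graph $G$ is a tree with at most $J$ extra edges. At most $4J$ pieces have positive genus. Indeed, after discarding the endpoints of the extra edges, the pieces split into two classes of pairwise non-adjacent ones, and in each class we can pick disjoint cycles around one handle of each non-planar piece. Finally, at most $2n/L$ pieces are discs. So $G$ has $O(n/L+J)$ leaves, and the pieces which are not annuli have total degree $O(n/L+J)$ in $G$.

Fix $\ell$. All but $O(\ell(n/L+J))$ of the selected cycles are followed, on a chosen side, by $\ell$ consecutive annuli, whose union we call a \emph{tube}. The numbers of edges of the tubes add up to at most $4\ell n$. For $L$ large, the expected number of tubes with between $\ell$ and $16\ell/\delta$ edges is therefore at least $\delta n/2$.

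We now bound this number from above. A tube is a copy of a planar patch $e$ with two holes of bounded length, in each of which we mark a side. Sort these patches into finitely many classes, according to the two words and to the difference of labels between the marked sides. Those containing a type outside $S$ have $o(n)$ copies. Among the others, fix a reference patch $e_0$ in each class. Replacing $e$ by $e_0$ preserves the genus and the constellation property. After rooting at the first marked side, the expected number of copies of $e$ is thus at most
\[
n\,\frac{Z(\ff-\ff(e)+\ff(e_0),g)}{Z(\ff,g)}=n\,\frac{\bt^e}{\bt^{e_0}}+o(n),
\]
where $\ff(e)$ is the profile of $e$. The sum of $\bt^e$ over a class is finite. Indeed, Lemma \ref{lem:moves} turns the two holes into $X^q$ and $Y^q$ for some $q\ge1$, and the results are counted by \eqref{eq:cyl}, which is finite by Lemma \ref{lem:finite}. Hence $\delta/2$ is bounded by the tail, from size $\ell$ on, of a convergent series. This is absurd for $\ell$ large.
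\end{proof}

\subsection{End of the proof}

We claim that $\PP(e\subset M)\to\Pi(e)$ for every patch $e$, where $\Pi$ is built from \eqref{eq:hlimit}. We use repeatedly that $M$ is invariant under uniform rerooting, and that a copy of $e$ is determined by the position of any one of its sides.

If $e$ contains a type outside $S$, the probability tends to zero. Otherwise, by Lemma \ref{lem:bad}, up to an event of small probability every cycle of $e$ bounds a disc of $M$ with at most $L$ edges. Then $e$ is planar. Any two of its holes are separated by one of its cycles, so all holes but one have planar fillings of bounded size. Summing over these fillings, using \eqref{eq:hlimit} and letting $L\to\infty$ proves the claim.

Since $n(\alpha)=1$, the face glued to a given side of $e$ has a large degree with uniformly small probability. We may therefore pass to the limit in the decomposition of $\PP(e\subset M)$ according to one peeling step. This shows that $h$ is harmonic. By Theorem \ref{th:class} it does not depend on the subsequence, and Proposition \ref{prop:local} follows.\qed

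\section{A formula for the entropy}\label{sec:entropy}

It remains to check \eqref{eq:tangent}, which is a concavity property of $\log Z$. The idea is that a failure of concavity would produce two different local limits with the same weights, which Theorem \ref{th:class} forbids.

\subsection{A word on the spectral curve}

In this subsection the degrees are bounded by a fixed constant.

\begin{lem}\label{lem:curve}
If $\bt$ is subcritical, then \eqref{eq:node} has a solution with $\omega>0$. All nearby weights are subcritical, even if their support is larger, and $x,y,r,\omega$ depend smoothly on them. If $h_\bt$ is the harmonic function with $\Psi(k)=z_+^k-z_-^k$ on $d\Z$, then
\begin{equation}\label{eq:dA}
-\delta\Ar=2\omega\,\delta t+\sum_p\frac{h_\bt(X^p)\,\delta t_p^\circ+h_\bt(Y^p)\,\delta t_p^\bullet}p
\end{equation}
for variations within the support. Along the subcritical part of each ray $(\kappa\bt)_{\kappa>0}$, the area $\Ar$ decreases from $+\infty$ to $0$.
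\end{lem}

\begin{proof}
Let $z_x$ and $z_y$ be the minimizers of $x$ and $y$ on $(0,\infty)$. Lemma \ref{lem:variation} with $\delta=\partial_t$ gives $y'(z_x)<0$, that is $z_x<z_y$. The first equation of \eqref{eq:node} defines a nondecreasing function $r(\omega)$ starting from $z_x$, and the second a nonincreasing one starting from $z_y$. By nondegeneracy, the first tends to $\infty$ or the second tends to $0$, and they cross transversally at some $\omega>0$.

Write \eqref{eq:xy} as $u=G(u)$, in all the unknowns allowed by the degree bound. We claim that at a nonnegative solution with $z_x<z_y$, the nonnegative matrix $G'(u)$ does not have the eigenvalue $1$. An eigenvector would satisfy $\delta x/x'=\delta y/y'$ by Lemma \ref{lem:variation}. By the triangle inequality, the zeros of $x'$ lie in $|z|\le z_x$ and those of $y'$ in $|z|\ge z_y$. So this ratio is a Laurent polynomial. It is $O(z)$ at infinity and $O(z^2)$ at zero, hence it vanishes.

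Along a ray, the spectral radius of $G'(u)$ starts near $0$, so it is less than $1$ at all subcritical weights. Conversely, at a nonnegative solution where it is less than $1$, there is $u'>u$ with $G(u')<u'$ in every coordinate. This inequality persists for nearby weights, so their series $a_i,b_i$ converge, and so do the $\tau(w)$, which are polynomials in them. Smoothness follows from the implicit function theorem. Since the endpoints of the loop coincide, $\delta\Ar=-\int_{z_-}^{z_+}\Omega_\delta\,dz$, which is \eqref{eq:dA}.

Large multiples of $\bt$ are not admissible, as a gadget can be inserted repeatedly. At the end of the subcritical part of the ray, $u$ converges by Lemma \ref{lem:finite}. The limit has $z_x=z_y$, for otherwise its spectral radius would be less than $1$. So $\omega\to0$ and $\Ar\to0$, and in particular $\Ar>0$. Finally, as $\kappa\to0$, the $a_i$ and $b_i$ with $i\ge1$ tend to $0$, so $\omega\to\infty$ uniformly in $t\in[1,2]$. Thus $\Ar\ge\int_1^22\omega\,dt\to\infty$.
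\end{proof}

When $\HH_\bt$ exists, let $|\sigma|\alpha_\sigma(\bt)$ be the probability that its root edge is incident to a face of type $\sigma$. Let $\deg$ be the number of edges leaving the origin of the root, and put
\[
2\theta(\bt)=1-F(\alpha(\bt))-\E[1/\deg].
\]
The function $1/\deg$ is bounded and continuous for the local topology. In a finite hypermap, its mean is the number of vertices per edge. So in Proposition \ref{prop:local} we necessarily have $(\alpha,\theta)=(\alpha(\bt),\theta(\bt))$.

On subcritical weights, set $\Gamma=2\theta(\bt)h_\bt(XY)$. The probabilities \eqref{eq:Pi} are continuous in $\bt$, also when some weights tend to zero, hence so is $\Gamma$. Peeling the root and using \eqref{eq:dA} gives
\begin{equation}\label{eq:gradA}
\frac{\partial\Ar}{\partial\log t_\sigma}=-\alpha_\sigma(\bt)\,h_\bt(XY).
\end{equation}
The area is unchanged by $(t_p^\circ,t_q^\bullet)\mapsto(\kappa^pt_p^\circ,\kappa^{-q}t_q^\bullet)$, and so is $\HH_\bt$. The scaling $(t,t_p^\circ,t_q^\bullet)\mapsto(\kappa t,\kappa^{1-p}t_p^\circ,\kappa t_q^\bullet)$ multiplies $x$ and $\Ar$ by $\kappa$. Differentiating it gives
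\begin{equation}\label{eq:euler}
\Ar=\big(1-F(\alpha(\bt))\big)\,h_\bt(XY)-2\omega .
\end{equation}

\begin{lem}\label{lem:triang}
We have $\Gamma=\Ar$ for subcritical weights supported on black digons and white triangles.
\end{lem}

\begin{proof}
Take $t_2^\bullet=1$, $t_3^\circ=\kappa$ and $R=a_{-1}$. System \eqref{eq:xy} gives $x=Rz+a_0+1/z$ and $y-x=\kappa R^2z^2-z$, with $1/R=1-2\kappa a_0$ and $a_0=\kappa(a_0^2+2R)$. Hence $z_+z_-=1/R$ and $z_++z_-=1/(\kappa R^2)$. Setting $\gamma=1/(4\cosh^2\omega)=\kappa^2R^3$, we find $R^2=1+8\gamma$. So $\kappa^2$ is the number $\lambda$ of \eqref{eq:BLd}, and
\[
h_\bt(XY)=h_\bt(Y^2)=\frac{z_-^{-1}-z_+^{-1}}\kappa=\frac{(1+8\gamma)\sqrt{1-4\gamma}}\gamma=\frac{2\omega}{D(\lambda)}.
\]
Choose $u$ with $\lambda_u=\lambda$. Since $\lambda_u$ increases with $u$, \eqref{eq:BL} shows that triangulations with $N/g\to u$ satisfy the assumptions of Proposition \ref{prop:local}. They have $6N$ oriented edges and $N+2-2g$ vertices, so $\E[1/\deg]=D(\lambda)$. We conclude by \eqref{eq:euler}.
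\end{proof}

\subsection{Bounded degrees}

Fix a finite nondegenerate set $S$ of types with degrees multiples of $m$, and an infinite set $\mathcal G$ of genera. Let $\mathcal P$ be the polytope of pairs $(\alpha,\theta)$ where $\alpha\ge0$ is balanced and supported in $S$, $n(\alpha)=1$ and $0\le2\theta\le1-F(\alpha)$. Let $\bar s(\alpha,\theta)$ be the largest possible value of
\[
\limsup\frac1n\log\frac{Z(\ff,g)}{(2g)!}
\]
over the sequences converging to $(\alpha,\theta)$, with $\ff$ supported in $S$ and $g\in\mathcal G$. This function is upper semicontinuous. By Lemma \ref{lem:coarse}, it is bounded above by a universal constant.

\subsubsection{Hypermaps with few vertices}

\begin{lem}\label{lem:few}
We have $\bar s\ge-\log m$ on $\mathcal P$. If $\alpha$ is supported on one white degree $p$ and one black degree $q$, and $2\theta=1-\frac1p-\frac1q>0$, then $\bar s(\alpha,\theta)=-2\theta\log(2m\theta)$, and the right-hand side of \eqref{eq:s} equals $-2\theta\log(2\theta)$.
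\end{lem}

\begin{proof}
Let $2\theta=1-F(\alpha)>0$. For each large $g$, choose $\ff$ with $\ff/n\to\alpha$ and $k:=n-F+1\in[2g-O(1),2g]$. Glue the faces along a fixed tree. For each label there remain as many free white sides as black ones, so we get at least $k!/m^k$ distinct constellations, all of genus at most $g$. A fraction at least $1/n$ of them have the same genus $g'$, and $g-g'=o(n)$ by Lemma \ref{lem:coarse}.

We then insert $g-g'$ copies of a fixed patch of genus one. Such a patch is obtained from a planar one with hole $X^dX^dY^dY^dXY$, by gluing the first block to the third and the second to the fourth. This proves $\bar s\ge-\log m$ at $(\alpha,\theta)$. The bound extends to $\mathcal P$ by \eqref{eq:monotone} and semicontinuity.

For two degrees $p$ and $q$ we count more precisely. With numbered faces and labeled corners there are $(n/m)!^m$ gluings. Up to a polynomial factor, rooted constellations are the connected gluings divided by $\prod_\sigma(|\sigma|/m)^{f_\sigma}f_\sigma!$. By a union bound over the possible components, the proportion of disconnected gluings is at most
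\[
\sum_{0<j<n/m}\binom{n/m}j^{m/p+m/q-m}\longrightarrow0 .
\]
Stirling's formula and the previous argument give $\bar s\ge-2\theta\log(2m\theta)$.

For the upper bound, take any sequence converging to this point. It has $v=o(n)$ vertices. We choose the sides lying on a spanning tree of the vertices, in $\mathrm e^{o(n)}$ ways. We match the other sides, in at most $(n-v+1)!\,m^{-n}\mathrm e^{o(n)}$ ways. The chosen sides are then matched without crossings in the single remaining hole, in at most $4^v$ ways. As $n-v+1=2g+F-1$,
\[
\frac{Z(\ff,g)}{(2g)!}\le\frac{(2g+F)!}{(2g)!\,\prod_\sigma f_\sigma!\,|\sigma|^{f_\sigma}}\;m^{F-n}\,\mathrm e^{o(n)}=(2m\theta)^{-2\theta n}\mathrm e^{o(n)}.
\]

We finally compute the infimum. As $\Ar$ is decreasing, we let the other weights tend to zero. The expression in \eqref{eq:s} is then invariant under both rescalings, so we may take $t_p^\circ=t_q^\bullet=1$ and maximize $\Ar$ by letting $t\to0$. For fixed $z$, the point $(x,y)$ tends to $(z^{1-q},z^{-1})$. For $z=\xi/a_{-1}$, it tends to $(\xi,\xi^{p-1})$. These two curves cross transversally at $(1,1)$. Between the two regimes, $x$ and $y$ are convex and small, so this part contributes little to the integral. Hence $\Ar$ tends to the area between $x=y^{q-1}$ and $y=x^{p-1}$ in the unit square, which is $1-\frac1p-\frac1q=2\theta$.
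\end{proof}

\subsubsection{Concavity and integration}

\begin{prop}\label{prop:bar}
On $\mathcal P$, we have $\bar s=s_S-2\theta\log m$, where $s_S$ is the right-hand side of \eqref{eq:s}.
\end{prop}

\begin{proof}
\emph{Concavity.} Every affine function on $\mathcal P$ can be written $c\theta-\langle\alpha,\log\bt\rangle$ with $\bt\in(0,\infty)^S$. Suppose that such a function lies above $\bar s$ and touches it at $(\alpha,\theta)$. Take a sequence attaining $\bar s(\alpha,\theta)$, and add $\lfloor\sqrt n\rfloor\Delta_0$ to its profiles. By \eqref{eq:monotone}, the new sequence and all its bounded perturbations still attain $\bar s(\alpha,\theta)$. So \eqref{eq:tangent} holds. By Proposition \ref{prop:local}, $\bt$ is admissible and the contact point is $(\alpha(\bt),\theta(\bt))$. In particular, \emph{the contact point is unique}.

At an interior point of $\mathcal P$, take a supporting affine function of the concave envelope of $\bar s$. The point is a convex combination of contact points of this function, hence is itself one. So $\bar s$ equals its concave envelope in the interior, and on all of $\mathcal P$ by semicontinuity. In other words,
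\begin{equation}\label{eq:legendre}
\bar s=\inf_{\phi(\bt)<\infty}\big(\theta\phi(\bt)-\langle\alpha,\log\bt\rangle\big),\qquad\phi(\bt):=\inf\{c:\ \bar s\le c\theta-\langle\alpha,\log\bt\rangle\text{ on }\mathcal P\}.
\end{equation}

The function $\phi$ is nondecreasing, lower semicontinuous and convex in $\log\bt$. Let $\mathcal V$ be the interior of $\{\phi<\infty\}$. It contains all small weights, and consists of subcritical ones. If $\phi(\bt)<\infty$, a contact point exists by compactness, and $\bt\in\mathcal V$ if and only if it is not on the face $\theta=0$. On $\mathcal V$, the uniqueness of the contact point makes $\phi$ continuously differentiable, with gradient $\alpha(\bt)/\theta(\bt)$ in $\log\bt$. By \eqref{eq:gradA},
\begin{equation}\label{eq:dphi}
\boxed{d\phi=-2\,d\Ar/\Gamma\quad\text{on }\mathcal V.}
\end{equation}

\emph{Integration.} Suppose that $\Gamma=\Ar$ on $\mathcal V$. Then $\phi=K-2\log\Ar$ there, for a constant $K$. A subcritical limit point of $\mathcal V$ in $(0,\infty)^S$ has $\phi<\infty$ and $\Gamma>0$, so it lies in $\mathcal V$. Hence $\mathcal V$ is the whole subcritical region, and $\phi=\infty$ elsewhere. Lemma \ref{lem:few} and \eqref{eq:legendre} give $K=-2\log m$, as desired.

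It remains to prove that $\Gamma=\Ar$. Take first $m=1$, and let $S$ contain all types up to some degree at least $3$. Consider a level set $\Sigma=\{\Ar=a\}$ that meets $\mathcal V$. It is a connected hypersurface, since it cuts each ray once and transversally. By \eqref{eq:dphi}, $\phi$ is locally a function of $\Ar$ on $\mathcal V$, and so is $\Gamma$. Both are therefore constant on each component of $\Sigma\cap\mathcal V$. A limit point of such a component in $\Sigma$ has $\phi<\infty$ and $\Gamma>0$, so it lies in $\mathcal V$. Thus $\Sigma\subset\mathcal V$, and $\Gamma$ is constant on $\Sigma$.

By Lemma \ref{lem:curve}, the closure of $\Sigma$ contains weights as in Lemma \ref{lem:triang} with area $a$. So $\Gamma=a$ on $\Sigma$. For this choice of $S$, the integration above then gives $\Gamma=\Ar$ on the whole subcritical region. By continuity, the equality holds for all subcritical weights, whatever their support. As $\Gamma$ and $\Ar$ do not involve $m$, this concludes.
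\end{proof}

\subsubsection{Existence of the limit}

\begin{prop}\label{prop:bounded}
Let $(\ff,g)$ converge to $(\alpha,\theta)$, where $\ff$ and $\alpha$ have support $S$ and $2\theta<1-F(\alpha)$. Then $Z(\ff,g)=(2g)!\,m^{-2g}\exp(n\,s_S(\alpha,\theta)+o(n))$.
\end{prop}

\begin{proof}
The upper bound is Proposition \ref{prop:bar}, with $\mathcal G$ the set of all genera. For the lower bound, assume first that $\theta>0$, and let $\mathcal G$ be the set of genera of an arbitrary subsequence. For $\theta'$ slightly larger than $\theta$, some sequence $(\ff',g)$ with $g\in\mathcal G$ attains $\bar s(\alpha,\theta')$. Then $\ff-\ff'$ is eventually the profile of a gadget. We apply \eqref{eq:monotone} and let $\theta'\downarrow\theta$.

Now let $\theta=0$. The concavity argument also applies with $\mathcal G=\{0\}$, on the face $\theta=0$ of $\mathcal P$. It writes the planar function $\bar s$ as an infimum of $-\langle\alpha,\log\bt\rangle$ over certain admissible weights. These are limits of subcritical weights, so this function is at least $s_S(\alpha,0)$. Fix $\eps>0$, and then a large profile $\ff'$ with $n'$ edges, such that $\ff'/n'$ is very close to $\alpha$ and $Z(\ff',0)\ge\exp(n'(s_S(\alpha,0)-\eps))$. Opening an edge which is not a loop gives at least $Z(\ff',0)/n'$ gadgets with profile $\ff'$.

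The proof of Lemma \ref{lem:few} provides $(2g)!\,\mathrm e^{-O(g)}$ constellations of genus $g$ with a common profile of size $O(g+1)=o(n)$. At their root we insert $N=\lfloor(1-\eps)n/n'\rfloor$ of these gadgets in series, and one last gadget to reach the profile $\ff$. The construction can be inverted once the $N+2$ junction edges are marked, which costs a factor $(Cn')^N$. Letting $n'\to\infty$ and $\eps\to0$ concludes.
\end{proof}

\subsection{Conclusion of the proof of Theorems \ref{th:main} and \ref{th:entropy}}

Let $(\ff,g)$ be as in Theorem \ref{th:main}. Since $F(\alpha)<1$, the support of $\alpha$ contains a finite nondegenerate set $S_0$ whose degrees have gcd $d$. Let $S\supset S_0$ be a finite subset of this support, large enough for $\eps=\sum_{\sigma\notin S}|\sigma|\alpha_\sigma$ to be small. The constants below do not depend on $S$.

By Lemma \ref{lem:moves}, a face of degree $k\in d\Z$ can be replaced by a planar patch with the same contour, made of $O(k)$ faces with types in $S_0$: one iterates a fixed passage from $X$ to $X^{d+1}$, or from $Y$ to $Y^{d+1}$. Doing so for all faces with types outside $S$ gives a profile $\ff^+$. The operation is inverted by marking the $O(\eps n)+o(n)$ new edges. In the other direction, remove from $\ff$ all the types outside $S$, together with $O(\eps n)+o(n)$ faces with types in $S_0$, chosen so that the removed faces form the profile of a gadget. This gives a profile $\ff^-$, and
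\[
Z(\ff^-,g)\le Z(\ff,g)\le\mathrm e^{O(\sqrt\eps\,n)+o(n)}\,Z(\ff^+,g).
\]

Extend $s_S$ by homogeneity of degree one. It is concave, and bounded independently of $S$ by Lemmas \ref{lem:coarse} and \ref{lem:few}. The limit points of $\ff^\pm/n$ agree with $\alpha$ on $S\setminus S_0$, and up to $O(\eps)$ on $S_0$. They can be moved by a fixed amount in every balanced direction supported in $S_0$ without leaving the domain. So $s_S$ is Lipschitz in these directions, uniformly in $S$. By Proposition \ref{prop:bounded}, all limit points of $\frac1n\log(m^{2g}Z(\ff,g)/(2g)!)$ lie in an interval of length $O(\sqrt\eps)$, which can be chosen independently of the sequence and of the divisor $m$ of $d$. Letting $S$ increase proves that the limit $s(\alpha,\theta)$ exists. If $\alpha$ has finite support we can take $\eps=0$, which gives \eqref{eq:s}.

The same applies to $\alpha+\beta$, for $\beta$ small, balanced and finitely supported within the support of $\alpha$. As a limit of concave functions, $\beta\mapsto s(\alpha+\beta,\theta)$ is concave, and it is defined near $0$ in every such direction. By the Hahn--Banach theorem, there are positive weights $\bt$ on the support of $\alpha$ such that
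\[
s(\alpha+\beta,\theta)\le s(\alpha,\theta)-\langle\beta,\log\bt\rangle .
\]
This gives \eqref{eq:tangent}, and Proposition \ref{prop:local} completes the proof of Theorem \ref{th:main}.

Finally, let $\alpha$ have finite support and let $\theta>0$. By homogeneity, the last inequality defines an affine function touching $\bar s$ at $(\alpha,\theta)$. So $\bt\in\mathcal V$, and $\bt$ attains the infimum in \eqref{eq:s}. This completes the proof of Theorem \ref{th:entropy}.\qed

\section{Some concluding remarks}

Accessibility entered at one decisive point. It identifies harmonic functions on words with linear forms on the commutative ring generated by $x(z)$ and $y(z)$, where multiplication forces uniqueness. Passing from a marked vertex to a point at infinity amounts to replacing $[z^0]$ by $\sum_{k\ge1}r^k[k]_\omega[z^k]$. Uniqueness then yields the concavity of the entropy, which takes the place of the bounded ratio lemma and of the two holes argument of \cite{BL21,BL22}.

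Along the way we proved that $\E[1/\deg]=\log(z_+/z_-)/h_\bt(XY)$ for all subcritical weights. Our proof transports this identity from triangulations along the level sets of the area. A direct proof by slices would be welcome, and would make the article independent of \eqref{eq:BL}.

We have not determined the subexponential factor in Theorem \ref{th:main}. Nor does the method allow us to prescribe the vertex degrees as well, since no analogue of \eqref{eq:access} is known to us for three profiles.

\end{document}
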